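\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
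\newcommand{\fc}{\mathfrak c}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\tR}{\widetilde R}
\newcommand{\sh}{\mathsf h}
\newcommand{\sT}{\mathsf T}
\newcommand{\sU}{\mathsf U}
\newcommand{\Sa}{S_{\mathrm{alg}}}
\newcommand{\Sc}{S_{\mathrm c}}
\newcommand{\Qa}{Q_{\mathrm{alg}}}
\newcommand{\Qc}{Q_{\mathrm c}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ho}{\mathbin{\widehat\otimes}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}
\title{Locally analytic representations of $\GL_2(F)$\\ along the supercuspidal de Rham locus}
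\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For any $p$-adic field $F$, we determine the category of locally $F$-analytic representations of $\GL_2(F)$ generated by a supercuspidal summand of the de Rham complex of the Drinfeld tower. Its derived category is that of coherent sheaves on the Grothendieck--Springer resolution of $\mathfrak{sl}_2$ supported on $\bP^1$.
\end{abstract}

\section{Introduction}\label{secInt}

Let $F$ be a finite extension of $\Q_p$, $G=\GL_2(F)$, and $E$ a sufficiently large finite extension of $F$. Let $\pi$ be an irreducible supercuspidal smooth representation of $G$ over $E$. The de Rham complex of the Drinfeld tower attaches to $\pi$ a locally $F$-analytic representation $\pi_c$, a two-dimensional vector space $M$, and for each line $\cL\subset M$ an extension
\begin{equation*}
0\ra \pi\ra \pi(\cL)\ra \pi_c\ra 0 .
\end{equation*}
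The line $\cL$ plays the role of a Hodge filtration. When $F=\Q_p$, the representation $\pi(\cL)$ corresponds, up to twist, to the de Rham Galois representation of Hodge--Tate weights $(0,1)$ defined by $\pi$ and $\cL$ (\cite{DLB}). For general $F$, these representations occur in the pro-\'etale cohomology of the tower (\cite{CDN}) and in the completed cohomology of Shimura curves (\cite{QS}).

The categorical $p$-adic Langlands program (\cite[\S~6.2]{EGH}) predicts much more than a matching of individual objects: locally analytic representations should be described by coherent sheaves on a stack of $(\varphi,\Gamma)$-modules. Put $\fg=\mathfrak{sl}_2$ over $E$, and let
\begin{equation*}
f:\tg=\{(\nu,\ell)\in\fg\times\bP^1\ |\ \nu\ell\subset\ell\}\longrightarrow \fg
\end{equation*}
be the Grothendieck--Springer resolution. In weights $(0,0)$, the $F$-analytic deformations with fixed determinant of the parameter of $\pi$ form the completion of $\fg$ at $0$ (Remark~\ref{remGal}). Passing to regular weights amounts to a base change along $f$ (\cite[\S~1.3]{Wu}), and $f^{-1}(0)=\bP^1$ is the space of Hodge filtrations. This leads to the following problem, a locally analytic counterpart of the one solved by Pa\v{s}k\=unas \cite{Pa} for mod $p$ and Banach representations of $\GL_2(\Q_p)$.

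\begin{problem}\label{prob}
Compute all extension groups between $\pi$, $\pi_c$ and the $\pi(\cL)$, and determine the derived category that they generate. Is it the derived category of coherent sheaves on $\tg$ supported on $\bP^1$?
\end{problem}

The equality $\dim\Ext^1_G(\pi_c,\pi)=2$ is part of a conjecture of Breuil \cite{Br}. It was proved by Ding \cite{Di1} for $F=\Q_p$ and by Su \cite{Su} in general (see also \cite{QS}); Su also treats $\Ext^1_G(\pi,\pi_c)$. For $F=\Q_p$, Li, Su and Wu recently showed that the groups $\Ext^i_G(\pi(\cL),\pi(\cL))$ are finite dimensional and satisfy a duality $i\leftrightarrow 3-i$. They leave the calculation of these groups and of the derived category to future work (\cite[Thm.~1.8, Rem.~1.10]{LSW}). We solve Problem~\ref{prob} for all $F$, all $p$, all $\pi$ and all regular weights, with an affirmative answer to the question (Theorem~\ref{thmreg} and Corollary~\ref{corext}). Our equivalence turns translation to and from the wall into $Rf_*$ and $Lf^*$, as asked in \cite[Question~1.4]{Wu}.

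The main step takes place on the wall, that is, in weights $(0,0)$. Colmez \cite{Co} found, for $F=\Q_p$, that the vectors killed by $u_+=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ then form two copies of the Kirillov model, and \cite{Di1} uses this multiplicity to control extensions. We use it to construct a $2\times2$ matrix $\Theta$ over the deformation algebra, which is \textit{a priori} non-commutative. In view of Dospinescu's formulas \cite{Do} for $\GL_2(\Q_p)$, this matrix is a substitute for the Sen operator. We prove that its entries generate the algebra and that its trace is zero. Commutativity follows, and a bound on $\Ext^2$ shows that there are no further relations. All three inputs come from comparing Lie algebra cohomology with logarithmic de Rham cohomology on the square of the half-plane.

\begin{remark}
No $(\varphi,\Gamma)$-module is used in the proofs. We do not construct the functor of \cite{EGH} on all representations, and we prove no local-global compatibility for our equivalence. Topological irreducibility of $\pi_c$ is neither used nor proved.
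\end{remark}

\section{Main results}\label{secMain}

We first fix the notation and state the facts that we need on the tower. Let $u_+,h,u_-$ be the standard basis of $\fg$ and $\fc=(h-1)^2+4u_+u_-$ the Casimir element. Write $(-)^\vee$ for continuous duals and $\Hom$, without subscript, for continuous $E$-linear maps. Let $V$ be the standard representation of $G$.

Let $K$ be an open subgroup of $G$ containing the centre. A \emph{Fr\'echet $K$-module} is a Fr\'echet space over $E$ on which $K$ acts by continuous automorphisms, the action of a compact open subgroup $K_0$ extending to a continuous action of the locally $F$-analytic distribution algebra $\cD(K_0)$. The duals of locally $F$-analytic representations of compact type are of this kind (\cite{ST1}). The Fr\'echet $K$-modules with a given central character form an exact category, in which all short exact sequences are allowed. We denote its Yoneda groups by $\Ext^i_K$, so that \emph{the central character is always fixed}. See Remark~\ref{remabs} for the comparison with abstract modules.

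Let $\varpi$ be a uniformizer, $D$ the quaternion division algebra over $F$, and $\bH=\bP^1\setminus\bP^1(F)$ the Drinfeld half-plane over $E$, with coordinate $z$. A layer of the Drinfeld tower, divided by $\varpi^{\Z}$, is a $G$-equivariant finite \'etale covering $q:\Sigma\ra\bH$ whose Galois group $\Gamma$ is a quotient of $D^\times/\varpi^{\Z}$. For a representation $\tau$ of $\Gamma$, let $\cV_\tau=\Hom_\Gamma(\tau,q_*\cO_\Sigma)$. This is a $G$-equivariant vector bundle with connection, and $\tau\mapsto\cV_\tau$ is a symmetric tensor functor. For $E$ large enough we have the following (see \cite[\S~0.1, Thm.~0.4]{CDN}, \cite[\S\S~1, 2.1, 2.2]{Su}, and \cite{SS1} for $\bH$ itself).
\begin{itemize}
\item[(T1)] The centre of $G$ acts on $\cV_\tau$ by the inverse of the central character of $\tau$, and $\fg$ acts through the connection. The sections over a $K$-stable affinoid form a Banach $K$-module.
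\item[(T2)] If $\tau=\chi\circ\Nrd$, then $\cV_\tau\cong\cO\otimes(\chi^{-1}\circ\det)$. The group $H^1_{\dR}(\bH)$ is the dual of the smooth Steinberg representation $\St$, i.e.\ the space of linear forms of total mass zero on $C^\infty(\bP^1(F),E)$. The class of $d\log(z-a)$ is $\delta_a-\delta_\infty$.
\item[(T3)] If $\tau$ is irreducible of dimension $>1$, with supercuspidal Jacquet--Langlands transfer $\pi_\tau$, then $H^0_{\dR}(\bH,\cV_\tau)=0$ and $H^1_{\dR}(\bH,\cV_\tau)\cong(\pi_\tau^\vee)^{\oplus2}$ as Fr\'echet $G$-modules.
\end{itemize}

Let $\omega$ be the central character of $\pi$. After an unramified twist we have $\omega(\varpi)=1$, and $\pi=\pi_\rho$ for a representation $\rho$ of a suitable $\Gamma$. Put $\cV=\cV_\rho$ and $H=H^1_{\dR}(\bH,\cV)=M\otimes\pi^\vee$, so that $\dim M=2$. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ put $j(g)=a-cz$. For $m\in\Z$, let $\cV^{(m)}$ be $\cV$ with the action $s\mapsto j(g)^{-m}g(s)$, and let $P_m=\cV^{(m)}(\bH)$. With $\partial=\nabla_{d/dz}$, we have on $\cV^{(m)}$
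\begin{equation}\label{lie}
u_+=-\partial,\qquad h=-2z\partial-m,\qquad u_-=z^2\partial+mz,\qquad \fc=(m-1)^2.
\end{equation}
The module of $\cV$-valued $1$-forms is $P'=P_2\otimes\det$, whence an exact sequence
\begin{equation}\label{dRseq}
0\ra P_0\xrightarrow{\ \partial\ }P'\ra M\otimes\pi^\vee\ra0 .
\end{equation}
By definition $\pi_c^\vee=P_0$, and $\pi(\cL)^\vee$ is the preimage of $\cL\otimes\pi^\vee$ in $P'$.

Put $S=P_1$, and let $\cC_0$ be the category of Fr\'echet $G$-modules with central character that are finite successive extensions of $S$. For $k\geq1$, define $\cC_k$ in the same way from the two modules
\begin{equation*}
\Sa=\Sym^{k-1}V\otimes\pi^\vee,\qquad \Sc=P_{1-k}.
\end{equation*}
The index $k$ is the difference of the Hodge--Tate weights. By the admissibility theorem of Qiu and Su (\cite[\S~1.3]{QS}), the objects of these categories are dual to admissible representations; our proofs do not depend on this.

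For $X\in\cC_0$, the operator $u_+$ is injective with closed image, by (\ref{dRseq}) and induction. So $X\mapsto\overline X:=X/u_+X$ is exact. Let $\Theta$ be the endomorphism $h-1$ of $\overline X$. Then
\begin{equation}\label{theta}
\Theta^2=\fc\ \text{ on }\overline X,\qquad h-1=2u_+z\ \text{ on }\cV^{(1)} .
\end{equation}
Thus $\Theta$ is zero on $\overline S=H$, and is nilpotent in general. It commutes with the mirabolic subgroup, and $\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)\in\mathfrak{gl}_2$ acts as $\Theta/2$. Multiply the action of $\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)$ on $\overline X$ by $\exp(-\frac12\log(a)\Theta)$, for a fixed branch of the logarithm. Then $\overline X{}^\vee$ becomes a smooth mirabolic representation, and a successive extension of copies of $\pi$. By the theory of the Kirillov model (\cite[\S~3]{BZ}), $\pi$ is absolutely irreducible under the mirabolic subgroup and has no smooth self-extension. Hence, functorially in $X$,
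\begin{equation*}
\overline X=W(X)\otimes\pi^\vee ,
\end{equation*}
where $W$ is an exact functor to finite dimensional vector spaces, $W(S)=M$, and $\Theta\in\End(W)$.

\begin{theorem}\label{thmwall}
The category $\cC_0$ is equivalent to the category of modules of finite length over $R=E[[a,b,c]]$. The equivalence can be chosen so that $W$ is the functor $Y\mapsto Y^{\oplus2}$ and
\begin{equation*}
\Theta=\begin{pmatrix}a&b\\c&-a\end{pmatrix},\qquad \fc=a^2+bc .
\end{equation*}
\end{theorem}

We use $\Theta$ to identify $R$ with the completed local ring of $\fg$ at $0$.

\begin{remark}\label{remGal}
This is also a Galois deformation ring. A twist of the parameter of $\pi$ is an irreducible representation $r$ of $\Gal_F$ with finite image. Its deformation ring on Artinian $E$-algebras, with fixed determinant, is formally smooth of dimension $3[F:\Q_p]$, since $H^0$ and $H^2$ of $\mathrm{ad}^0r$ vanish. After a choice of bases, the Sen operators at the embeddings $F\hookrightarrow E$ define a map from the deformation space to the completion of $\fg^{[F:\Q_p]}$ at $0$. A first order deformation with zero Sen operator has finite image on inertia (\cite{Se}), so its class is unramified, hence zero. The map is therefore an isomorphism. Requiring the Sen operator to vanish at all but the given embedding defines the $F$-analytic deformation ring. It is thus isomorphic to $R$, with $\Theta/2$ corresponding to the universal Sen operator. The isomorphism depends on the choices made.
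\end{remark}

Let $\bS=E[[x_1,x_2,y_1,y_2]]$ with $\deg x_i=-1$ and $\deg y_i=1$, and let $\bS_n$ be the space of series all of whose monomials have degree $n$. We identify
\begin{equation}\label{conifold}
\tR:=R[\lambda]/(\lambda^2-a^2-bc)=\bS_0\quad\text{by}\quad\lambda+\Theta=(x_iy_j)_{i,j},
\qquad\text{and put}\quad
\Lambda=\begin{pmatrix}\bS_0&\bS_1\\ \bS_{-1}&\bS_0\end{pmatrix}.
\end{equation}
Let $\sU(Y)=V\otimes Y$, and let $\sT(X)$ be the generalized kernel of $\fc$ on $V^\vee\otimes X$. We will see that these define functors $\sU:\cC_0\ra\cC_1$ and $\sT:\cC_1\ra\cC_0$.

\begin{theorem}\label{thmreg}
\begin{enumerate}
\item[(1)] For $k\geq1$, $\cC_k$ is equivalent to the category of right $\Lambda$-modules of finite length.
\item[(2)] For $k\geq1$, there is an equivalence with the category of complexes supported on $\bP^1=f^{-1}(0)$,
\begin{equation*}
D^b(\cC_k)\xrightarrow{\ \sim\ }D^b_{\bP^1}(\Coh\tg),\qquad \Sc\mapsto\cO_{\bP^1},\quad \Sa\mapsto\cO_{\bP^1}(-1)[1].
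\end{equation*}
For $k=1$, together with Theorem~\ref{thmwall}, it identifies $\sT$ with $Rf_*$ and $\sU$ with $Lf^*$.
\item[(3)] For $k\geq0$, all $X,Y\in\cC_k$ and all $i$, the map $\Ext^i_{\cC_k}(X,Y)\ra\Ext^i_G(X,Y)$ is bijective.
\end{enumerate}
\end{theorem}

For a line $\cL\subset\Ext^1_G(\Sa,\Sc)$, let $X_\cL$ be the corresponding non-split extension. For $k=1$ this $\Ext^1$ is $M$ (Lemma~\ref{lemcross}), and $X_\cL=\pi(\cL)^\vee$.

\begin{corollary}\label{corext}
Let $k\geq1$.
\begin{enumerate}
\item[(1)] For $X,Y\in\cC_k$ we have $\Ext^i_G(X,Y)\cong\Ext^{3-i}_G(Y,X)^\vee$. The dimensions for $i=0,1,2,3$ are
\begin{equation*}
(1,0,0,1)\ \text{ for }(\Sa,\Sa),\ (\Sc,\Sc),\qquad (0,2,2,0)\ \text{ for }(\Sa,\Sc),\ (\Sc,\Sa).
\end{equation*}
\item[(2)] The algebra $\Ext^*_G(X_\cL,X_\cL)$ is an exterior algebra on three generators of degree one, and $\Ext^*_G(X_\cL,X_{\cL'})=0$ for $\cL\neq\cL'$.
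\item[(3)] The successive self-extensions of $X_\cL$ in $\cC_k$ form the category of modules of finite length over the completed local ring of $\tg$ at a point of $\bP^1$. In particular the universal deformation ring of $X_\cL$, with fixed central character, is formally smooth of dimension $3$.
\end{enumerate}
\end{corollary}

\section{Proofs}

Let $\cA$ be the $E$-algebra generated by $z_1,z_2$ and the $(z_i-a)^{-1}$ for $a\in F$. Put $w=z_1-z_2$ and $\partial_+=\partial_1+\partial_2$, where $\partial_i=\partial/\partial z_i$. The group $G$ acts diagonally on $\cA$, and
\begin{equation}\label{gw}
g(w)=\det(g)\,j_1(g)^{-1}j_2(g)^{-1}\,w ,
\end{equation}
where $j_i(g)$ is $j(g)$ in the variable $z_i$. Let $\Omega^\bullet$ be the de Rham complex of $\cA$, and $\Omega^\bullet_{\log}$ the complex with logarithmic poles along $w=0$. For any $\cA$-module $N$ with integrable connection we have complexes
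\begin{equation}\label{three}
\DR_!(N):=w\Omega^\bullet_{\log}\otimes_\cA N\longrightarrow \DR(N):=\Omega^\bullet\otimes_\cA N\longrightarrow \DR_*(N):=\Omega^\bullet_{\log}\otimes_\cA N .
\end{equation}
The vector fields in $\fg$ are tangent to the diagonal, so they act on $N':=w\cA\otimes_\cA N$. Our two main calculations rest on the following lemma.

\begin{lemma}\label{keyL}
(1) The Chevalley--Eilenberg complex of $N'$ sits in an exact sequence
\begin{equation*}
0\ra\DR_!(N)\ra C^\bullet(\fg,N')\ra\DR_*(N)[-1]\ra0 .
\end{equation*}
(2) If $w$ is injective on $N$, the two maps in (\ref{three}) are injective with cokernels $\Delta$ and $\Delta[-1]$, where $\Delta$ is the de Rham complex of $N/wN$ on the diagonal. If $w$ is surjective on $N$, they are surjective with kernels $\Delta$ and $\Delta[-1]$, where $\Delta$ is the de Rham complex of the $w$-torsion $N'[w]$ on the diagonal.

All of this is functorial for horizontal maps that are semilinear with respect to an element of $G$.
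\end{lemma}
\begin{proof}
The complex $C^\bullet(\fg,N')$ is the complex of the Lie algebroid $\cA\otimes\fg$, which has the basis
\begin{equation*}
\xi_1=-u_+,\qquad \xi_2=-\tfrac12h+z_2u_+,\qquad \xi_3=u_-+\tfrac12(z_1+z_2)h-z_1z_2u_+ .
\end{equation*}
If $\fg$ is viewed as the space of vector fields on $\bP^1$, these are $\partial_z$, $(z-z_2)\partial_z$ and $(z-z_1)(z-z_2)\partial_z$. They act on $\cA$ as $\partial_+$, $w\partial_1$ and $0$. One computes $[\xi_1,\xi_2]=[\xi_1,\xi_3]=0$ and $[\xi_2,\xi_3]=\xi_3$. So the quotient by $\cA\xi_3$ is the algebroid of logarithmic vector fields, and the cochains killed by contraction with $\xi_3$ form $\DR_!(N)$. The element $\xi_3/w$ is $G$-invariant, being the vector field that vanishes at $z_1$ and $z_2$ and has derivative $1$ at $z_1$. It is also central. Contraction with it therefore identifies the quotient complex with $\DR_*(N)[-1]$. In coordinates, the subcomplex and the quotient are the Koszul complexes on $N$ of $(\partial_+,\partial_1w)$ and $(\partial_+,w\partial_1)$.

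For (2), restriction and residue identify $\Omega^\bullet/w\Omega^\bullet_{\log}$ and $\Omega^\bullet_{\log}/\Omega^\bullet$ with the de Rham complex of $\cA/w$ and its shift. Tensor with $N$, and use $\Tor_1^\cA(\cA/w,N)=N'[w]$.
\end{proof}

The next lemma is a form of Lazard's comparison theorem (cf.\ \cite{Ta}).

\begin{lemma}\label{lemLaz}
Let $K$ be compact modulo the centre, $X$ a Fr\'echet $K$-module and $Y$ a Banach $K$-module, both with the central character of one of the $\cC_k$. Then $K$ acts smoothly on $H^i(\fg,\Hom(X,Y))$, and
\begin{equation*}
\Ext^i_K(X,Y)=H^i(\fg,\Hom(X,Y))^K .
\end{equation*}
\end{lemma}
\begin{proof}
After a twist by a character of the determinant (recall that $E$ is large), the central character is trivial on an open subgroup $Z'$ of finite index in the centre. Our category is then a direct factor of that of Fr\'echet $K/Z'$-modules. So we may replace $K$ by the compact group $K/Z'$, whose Lie algebra is $\mathfrak{sl}_2(F)$.

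As $E$ is discretely valued, $\Hom(-,Y)$ is exact on Fr\'echet spaces by the Hahn--Banach theorem. Hence $X\mapsto H^*(\fg,\Hom(X,Y))$ is a $\delta$-functor. Every $X$ is a quotient of $\cD(K)\ho X$, with action on the first factor. By \cite[Thm.~2.2]{ST1},
\begin{equation*}
\Hom(\cD(K)\ho X,Y)=\varinjlim_\alpha C^{\mathrm{la}}(K,\Hom(X_\alpha,Y)),
\end{equation*}
where $X_\alpha$ runs through the Banach completions of $X$. The substitution $\phi(g)\mapsto g^{-1}\circ\phi(g)$ turns the action of $K$ into left translation. By the locally analytic Poincar\'e lemma, the $\fg$-cohomology of this module vanishes in positive degrees, and in degree zero it consists of the locally constant functions. Dimension shifting shows that all the groups $H^i(\fg,\Hom(X,Y))$ are smooth. Their $K$-invariants thus form an effaceable $\delta$-functor, equal to $\Hom_K(X,Y)$ in degree zero.
\end{proof}

To pass from $K$ to $G$ we use the Bruhat--Tits tree, in the manner of \cite{SS2}; similar resolutions appear in \cite{LSW}. Fix $n\geq1$. For a vertex $v$, let $U_v\subset\bH$ be the affinoid lying over the closed ball of radius $n$ about $v$. For an edge $e=\{v,v'\}$ put $U_e=U_v\cap U_{v'}$. A \emph{system} $\cF$ consists of spaces $\cF_\sigma$ indexed by the vertices and edges, maps $\cF_v\ra\cF_e$ for $v\in e$, and a compatible action of $G$. It has an oriented cochain complex $C^\bullet(\cF)=[\prod_v\cF_v\ra\prod_e\cF_e]$, whose terms are coinduced from the stabilizers of a vertex and of an edge. Put $\sh^i(\cF)=H^i(C^\bullet(\cF)^G)$. This is a $\delta$-functor on the systems on which the centre acts trivially and the stabilizers act smoothly. We call $(\dim\sh^0,\dim\sh^1)$ the \emph{type} of $\cF$. Consider the systems
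\begin{equation*}
\cE^i_\sigma=H^i_{\dR}(U_\sigma,\End\cV),\qquad \cG_\sigma=H^\vee\otimes H^1_{\dR}(U_\sigma,\cV).
\end{equation*}

\begin{lemma}\label{lemtree}
(1) For an equivariant vector bundle $\cW$ on $\bH$, the following sequence is exact:
\begin{equation*}
0\ra\cW(\bH)\ra\prod_v\cW(U_v)\ra\prod_e\cW(U_e)\ra0 .
\end{equation*}
(2) For $n$ large, we have $H^0_{\dR}(U_\sigma,\cV)=0$ and $\cE^0_\sigma=H^0_{\dR}(\bH,\End\cV)$, and the map $\cE^0\ra\cG$ given by the action on $H$ is injective. The systems $\cE^0$, $\cE^1$, $\cG$ have types $(1,0)$, $(0,1)$, $(4,0)$.
\end{lemma}
\begin{proof}
(1) For a finite subtree $T$, the union $U_T=\bigcup_{v\in T}U_v$ is affinoid. If a new vertex $v$ is attached to $T$ by an edge $e$, then $U_T\cap U_v=U_e$. By Tate's acyclicity theorem and induction, the analogue of our sequence for $T$ is exact. Pass to the limit, using $\varprojlim^1\cW(U_T)=0$ on the Stein space $\bH$.

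(2) As $n$ grows, the horizontal sections over $U_\sigma$ form a decreasing sequence of finite dimensional spaces. This gives the first two assertions. By (T2) and (T3), $H^0_{\dR}(\bH,\End\cV)$ is a sum of distinct characters of $G$, one of which is trivial. Each eigenline is spanned by an automorphism of $\cV$, coming from an isomorphism $\rho\otimes(\chi\circ\Nrd)\cong\rho$. So this space injects into $\End(H)$. A class in $H$ that vanishes on $U_\sigma$ for all $n$ is zero, since the primitives are unique and glue. By finite dimensionality, $\cE^0\ra\cG$ is injective for $n$ large.

Let $\cW$ be $\cV$ or $\End\cV$, and $\cF_\sigma=H^1_{\dR}(U_\sigma,\cW)$. An open subgroup of $G$ acts trivially on $\cF_\sigma$. Indeed, for small $\xi\in\mathfrak{sl}_2(F)$ we have $\exp(\xi)-1=\xi\sum_{m\geq0}\xi^m/(m+1)!$ on the Banach space of $1$-forms, and Lie derivatives of $1$-forms on a curve are exact. The system of horizontal sections is constant and the tree is contractible. So (1) and the snake lemma show that $C^\bullet(\cF)$ is a resolution of $H^1_{\dR}(\bH,\cW)$. This remains true on smooth vectors, which we denote by $(-)^\infty$, because one can average over a compact open subgroup orbit by orbit. The $C^i(\cF)^\infty$ are smoothly induced from subgroups that are compact modulo the centre. Hence they are injective among smooth representations with their central character.

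It follows that $\sh^*(\cE^1)$ is the smooth cohomology of $\PGL_2(F)$ in $H^1_{\dR}(\bH,\End\cV)^\infty$, and likewise for the constant system $\cE^0$. By (T2) and (T3), this representation is a direct sum of supercuspidals and twists of $\St$, with $\St$ itself occurring once. The only irreducible smooth representations with cohomology are the trivial one and $\St$, for which it is a line in degree $0$ and $1$ respectively (\cite{Ca}). This gives the first two types.

Finally take $\cW=\cV$. As $H^\infty$ is admissible and an open subgroup acts trivially on $\cF_\sigma$, Frobenius reciprocity gives $C^\bullet(\cG)^G=\Hom_G(H^\infty,C^\bullet(\cF)^\infty)$. Supercuspidals are projective for a fixed central character. So the cohomology of this complex is $\End_G(H^\infty)=\End(M)$, in degree $0$.
\end{proof}

We fix $n$ as in Lemma~\ref{lemtree}~(2).

\begin{proposition}\label{propext}
There is $t\in\{0,1\}$ such that the groups $\Ext^i_G(S,S)$ have dimensions $1,3+t,3+t,1$ for $i=0,1,2,3$, and vanish for $i\geq4$. A self-extension $X$ of $S$ in $\cC_0$ such that $\Theta=0$ on $\overline X$ is split.
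\end{proposition}
\begin{proof}
Let $U=U_\sigma$ and $N=\Hom(P',\cV(U))$. It is an $\cA$-module with connection by the rules
\begin{equation*}
z_1\phi=\phi\circ z,\qquad z_2\phi=z\circ\phi,\qquad \partial_1\phi=-\phi\circ\partial,\qquad \partial_2\phi=\partial\circ\phi,
\end{equation*}
and this structure is compatible with $G$. By (\ref{gw}) we have $N'=\Hom(S,\cV^{(1)}(U))$ equivariantly. Put $\cH^i_\sigma=H^i(\fg,N')$. Lemma~\ref{lemtree}~(1), Shapiro's lemma and Lemma~\ref{lemLaz} give exact sequences
\begin{equation}\label{MV}
0\ra\sh^1(\cH^{i-1})\ra\Ext^i_G(S,S)\ra\sh^0(\cH^i)\ra0 .
\end{equation}

By (\ref{dRseq}) and the Hahn--Banach theorem, $\partial_1$ is surjective on $N$ with kernel $\Hom(H,\cV(U))=H^\vee\otimes\cV(U)$. So the cohomology of $\DR(N)$ is $\cG_\sigma$, in degree $1$. The class of a closed $1$-form $\alpha$ is the map $H\ra H^1_{\dR}(U,\cV)$ induced by $\alpha(\partial_2)$.

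On the quasi-Stein space $\bH\times U$, restriction to the diagonal gives an exact sequence
\begin{equation*}
0\ra P'\ho\cO(U)\xrightarrow{\ w\ }P'\ho\cO(U)\ra(\Omega^1_{\bH}\otimes\cV)(U)\ra0 .
\end{equation*}
It has a continuous $\cO(U)$-linear splitting, since its last term is finite projective. Take continuous $\cO(U)$-linear maps to $\cV(U)$. We find that $w$ is surjective on $N$, and that $N'[w]=(\End\cV)(U)$ with its usual connection.

Lemma~\ref{keyL}~(2) now gives $H^0(\DR_!)=\cE^0$, $H^2(\DR_!)=H^2(\DR_*)=0$, and exact sequences
\begin{gather*}
0\ra\cE^1\ra H^1(\DR_!)\ra\cG\ra0,\\
0\ra H^0(\DR_*)\ra\cE^0\ra\cG\ra H^1(\DR_*)\ra\cE^1\ra0 .
\end{gather*}
The map $\cE^0\ra\cG$ sends $\phi$ to the class of $\phi\,dw$. Up to sign it is the injection of Lemma~\ref{lemtree}~(2), so $H^0(\DR_*)=0$. By Lemma~\ref{keyL}~(1),
\begin{equation*}
\cH^0=\cE^0,\qquad \cH^1=H^1(\DR_!),\qquad \cH^2=H^1(\DR_*),\qquad \cH^3=0 .
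\end{equation*}
By Lemma~\ref{lemtree}~(2), the first three systems have types $(1,0)$, $(3+t,t)$ and $(3,1)$, where $1-t$ is the rank of $\sh^0(\cG)\ra\sh^1(\cE^1)$. The dimensions follow from (\ref{MV}).

As $\sh^1(\cE^0)=\sh^0(\cE^1)=0$, the map $\Ext^1_G(S,S)\ra\cG_v$ is injective for any vertex $v$. Let $X$ be as in the statement, and let $X'$ be its push-out along $S\ra Y:=\cV^{(1)}(U_v)$. As $X'$ is the sum of the images of $X$ and $Y$, the hypothesis and (\ref{theta}) give $(h-1)X'\subset u_+X'$. Choose a topological splitting $X'=S\oplus Y$, and write $\xi(s,y)=(\xi s,\xi y+\kappa(\xi)s)$ for $\xi\in\fg$. The cocycle $\kappa$ represents the class of $X$ in $\cH^1_v$. Changing the splitting, we may assume that $\kappa$ lies in $\DR_!(N)$. Let $\alpha$ be its image in $\DR(N)$. The element $h-2z_1u_+$ acts on $\cA$ as $2w\partial_2$, so $\kappa(h-2z_1u_+)=2\alpha(\partial_2)$ as linear maps. By (\ref{theta}),
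\begin{equation*}
(0,\,2\alpha(\partial_2)s)=(h-1)(s,0)-2u_+(zs,0)\in u_+X' .
\end{equation*}
Since $u_+$ is injective on $S$, the map $\alpha(\partial_2)$ takes its values in $\partial Y$. So the class of $\alpha$ in $\cG_v$ is zero, and $X$ splits.
\end{proof}

We next study $S\ho S$, for which we need a sign. Put $\epsilon=\omega(-1)$. The following lemma is well known (cf.\ \cite{PR}).

\begin{lemma}\label{lemsign}
Let $\tau$ be $\pi$ or $\rho$, and let $\nu$ be $\det$ or $\Nrd$ accordingly. The bilinear forms $\mathbf b$ on $\tau$ such that $\mathbf b(gv,gv')=\omega(\nu(g))\mathbf b(v,v')$ form a line, and they satisfy $\mathbf b(v',v)=\epsilon\,\mathbf b(v,v')$.
\end{lemma}
\begin{proof}
The first assertion holds because the contragredient of $\tau$ is $\tau\otimes(\omega^{-1}\circ\nu)$. For the second we may extend scalars to $\overline E$. Choose a quadratic field $L$ in $M_2(F)$ or $D$, and an invertible element $\mathbf j$ inducing the non-trivial automorphism of $L$. Then $\mathbf j^2\in F^\times$ and $\nu(\mathbf j)=-\mathbf j^2$. By \cite[Lemme~8]{Wa}, $\tau|_{L^\times}$ is a sum of distinct characters. If $v$ is an eigenvector of character $\chi$, then $\mathbf jv$ spans the eigenspace of $\chi^{-1}(\omega\circ\nu)$. So $\mathbf b(v,\mathbf jv)\neq0$ for $\mathbf b\neq0$. We conclude by $\omega(\mathbf j^2)\mathbf b(\mathbf jv,v)=\mathbf b(\mathbf jv,\mathbf j^2v)=\omega(-\mathbf j^2)\mathbf b(v,\mathbf jv)$.
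\end{proof}

From now on let $N=(P_0\ho P_0)\otimes(\omega\circ\det)$, the twisted module of sections of $\cV\boxtimes\cV$ on $\bH\times\bH$. Then $w$ is injective on $N$. By (\ref{gw}), multiplication by $w$ gives an isomorphism
\begin{equation}\label{square}
(S\ho S)\otimes\det\cdot(\omega\circ\det)\xrightarrow{\ \sim\ }wN=N' .
\end{equation}
Exchanging the two factors defines an involution $\iota$ of $N$, of $N'$ and of the complexes (\ref{three}), which commutes with $G$ and with the inclusion $\DR_!(N)\subset C^\bullet(\fg,N')$. On the left side of (\ref{square}), $\iota$ is \emph{minus} the exchange. A superscript $\epsilon$ denotes the eigenspace $\iota=\epsilon$. Fix a form $\mathbf b\neq0$ on $\pi$ as in Lemma~\ref{lemsign}.

\begin{lemma}\label{lemsquare}
We have $H^0(\fg,N')=0$ and $H^2(\fg,N')^{G,\epsilon}=0$, and $H^1(\fg,N')$ is a finite sum of characters of $G$. Moreover there is a cocycle $\beta$, with class in $H^1(\fg,N')^{G,\epsilon}$, such that the image of $\beta(u_+)/w$ in
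\begin{equation*}
\overline S\ho\overline S=M\otimes M\otimes(\pi\otimes\pi)^\vee
\end{equation*}
is $\mathbf m\otimes\mathbf b$ for a non-zero alternating tensor $\mathbf m$.
\end{lemma}
\begin{proof}
The completed tensor product is exact on Fr\'echet spaces. So by (\ref{dRseq}) the cohomology of $\DR(N)$ is $(H\ho H)\otimes(\omega\circ\det)$, in degree $2$, and its $G$-invariants are $M\otimes M\otimes\mathbf b$. As $\iota$ changes the sign of $dz_1\wedge dz_2$, Lemma~\ref{lemsign} shows that
\begin{equation}\label{line}
H^2(\DR)^{G,\epsilon}=\textstyle\bigwedge^2M\otimes\mathbf b
\end{equation}
is a line. Let $\Delta$ be the de Rham complex of $N/wN=(\cV\otimes\cV)(\bH)\otimes(\omega\circ\det)$. By (T2) and (T3), $H^0(\Delta)$ is a finite sum of characters and $H^1(\Delta)^G=0$. By Lemma~\ref{lemsign} for $\rho$, the space $H^0(\Delta)^G$ is spanned by one section $\phi_0$, which satisfies $\iota\phi_0=\epsilon\phi_0$ and generates a direct summand $\cO\phi_0$ of the equivariant bundle with connection. Lemma~\ref{keyL}~(2) gives $H^0(\DR_!)=H^0(\DR_*)=0$, $H^1(\DR_!)=H^0(\Delta)$, and exact sequences
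\begin{gather}
0\ra H^1(\Delta)\ra H^2(\DR_!)\ra H^2(\DR)\ra0,\label{rel}\\
0\ra H^1(\DR_*)\ra H^0(\Delta)\ra H^2(\DR).\label{gysin}
\end{gather}

Lift $\phi_0$ to $\phi\in N^\epsilon$, and put $\eta=\phi\,dw/w$. As $\phi_0$ is horizontal, $\partial_+\phi\in wN$. So the form
\begin{equation*}
d\eta=-w^{-1}\partial_+\phi\;dz_1\wedge dz_2
\end{equation*}
has no pole. Its class $\gamma\in H^2(\DR)^{G,\epsilon}$ is the image of $\phi_0$ in (\ref{gysin}). Let $\widetilde\gamma$ be its class in $H^2(\DR_!)$.

\smallskip
\noindent\textbf{Claim:} $\gamma$ has no $G$-invariant lift to $H^2(\DR_!)$.
\smallskip

This is the self-intersection formula for the diagonal. By (\ref{gw}), we have for $g\in G$
\begin{equation*}
g\eta-\eta=w^{-1}(g\phi-\phi)\,dw-g\phi\,\big(d\log j_1(g)+d\log j_2(g)\big).
\end{equation*}
As $g\phi-\phi\in wN$, this form has no pole, and its pull-back to the diagonal is $-2\phi_0\,d\log j(g)$. By (T2), $g\widetilde\gamma-\widetilde\gamma$ is therefore the image of $-2\phi_0(\delta_{g\infty}-\delta_\infty)\in H^1(\Delta)$. If $\gamma$ had an invariant lift, the cocycle $g\mapsto\delta_{g\infty}-\delta_\infty$ would be a coboundary in $\St^\vee$. There would then be a $G$-invariant linear form of total mass $1$ on $C^\infty(\bP^1(F),E)$. But the trivial representation is not a direct summand of $C^\infty(\bP^1(F),E)$. The claim follows.

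In particular $\gamma\neq0$. So $H^1(\DR_*)^G=0$ by (\ref{gysin}), and $\gamma$ spans the line (\ref{line}). The claim and (\ref{rel}) then give $H^2(\DR_!)^{G,\epsilon}=0$. By Lemma~\ref{keyL}~(1), we have $H^0(\fg,N')=0$, $H^1(\fg,N')=H^0(\Delta)$ and $H^2(\fg,N')^G=H^2(\DR_!)^G$, which proves the first assertions. The class in $H^1(\fg,N')$ corresponding to $\phi_0$ is that of $\beta(\xi)=\xi\phi$. Finally, $\beta(u_+)/w=-w^{-1}\partial_+\phi$ has image $\gamma$.
\end{proof}

We will use two general facts. First, take finitely many objects of an exact category, each with endomorphism ring $E$ and with no non-zero maps between distinct ones. Their successive extensions form an abelian exact subcategory whose simple objects are the given ones (\cite[Thm.~2.5]{En}, extending a theorem of Ringel). As it is closed under extensions, its Yoneda groups map to those of the ambient category bijectively in degrees $\leq1$ and injectively in degree $2$. Second, let $Q$ be the direct sum of the projective covers of the simple objects, taken among pro-objects. Then maps from $Q$ identify this subcategory with the discrete right modules of finite length over the pseudo-compact algebra $\End(Q)$ (\cite[Ch.~IV]{Ga}).

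\begin{proof}[Proof of Theorem \ref{thmwall}]
By Proposition~\ref{propext}, $\End_G(S)=E$. So $\cC_0$ is the category of modules of finite length over a complete local $E$-algebra $(R,\fm)$, not yet known to be commutative, and $(\fm/\fm^2)^\vee=\Ext^1_G(S,S)$. The exact functor $W$ is the tensor product with a free $R$-module of rank $\dim M=2$. In a basis,
\begin{equation*}
\Theta=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad a,b,c,d\in\fm .
\end{equation*}
A linear form on $\fm/\fm^2$ that kills $a,b,c,d$ defines a self-extension on which $\Theta=0$, hence is zero by Proposition~\ref{propext}. So $a,b,c,d$ generate $R$ topologically. Put $s=a+d$.

\smallskip
\noindent(1) We show that $s$ vanishes in every commutative Artinian quotient $B$ of $R$. Let $X\in\cC_0$ correspond to the module $B$. It carries an action of $B$. Put
\begin{equation*}
N_B=\big((X\ho X)\otimes_{B\otimes B}B\big)\otimes\det\cdot(\omega\circ\det),
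\end{equation*}
and let $\iota$ be minus the exchange of the factors. For $B=E$ this is $N'$, by (\ref{square}). If $L_\bullet$ is a resolution of $E$ by finite free $B$-modules, then $L_\bullet\otimes_BX$ is a resolution of $S$ by Fr\'echet spaces. Its completed tensor square is a resolution of $S\ho S$, and it computes $\Tor^{B\otimes B}_*(E,X\ho X)$. So $X\ho X$ is flat over the Artinian local ring $B\otimes B$, and $N_B$ is flat over $B$. For a surjection $B\ra B'$ with one-dimensional kernel, we get an exact sequence $0\ra N'\ra N_B\ra N_{B'}\ra0$. By induction and Lemma~\ref{lemsquare}, these modules have no $\fg$-invariants, and the sequence
\begin{equation*}
0\ra H^1(\fg,N')\ra H^1(\fg,N_B)\ra H^1(\fg,N_{B'})\ra H^2(\fg,N')
\end{equation*}
is exact. Thus $H^1(\fg,N_B)$ is a finite successive extension of characters of $G$. The perfect group $\SL_2(F)$ acts trivially on it, and so does the centre, so $G$ acts through a finite group. As $H^2(\fg,N')^{G,\epsilon}=0$, a class in $H^1(\fg,N_{B'})^{G,\epsilon}$ lifts to $H^1(\fg,N_B)$, and by averaging it lifts to $H^1(\fg,N_B)^{G,\epsilon}$. By induction, the class of $\beta$ lifts to the class of a cocycle $\beta_B$ with values in $N_B$.

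Let $\gamma_B$ be the image of $\beta_B(u_+)$ in the quotient $\big(W(X)\otimes_BW(X)\big)\otimes(\pi\otimes\pi)^\vee$ of $N_B$. As $u_+N_B$ maps to zero in this quotient, $\gamma_B$ reduces to $\mathbf m\otimes\mathbf b$ modulo the maximal ideal of $B$. For the same reason, the cocycle relation $(h-2)\beta_B(u_+)=u_+\beta_B(h)$ gives
\begin{equation*}
(\Theta\otimes1+1\otimes\Theta)\gamma_B=0 .
\end{equation*}
Evaluate $\gamma_B$ at a pair $(v,v')$ with $\mathbf b(v,v')\neq0$, and project to $\bigwedge^2_BW(X)\cong B$. The result is a unit, since $\mathbf m$ is alternating and non-zero. The operator $\Theta\otimes1+1\otimes\Theta$ acts on $\bigwedge^2_BW(X)$ by $s$. So $s=0$ in $B$.

\smallskip
\noindent(2) We show that $s=0$ and that $R$ is commutative. By (\ref{theta}), $\Theta^2$ is a scalar matrix, that is, $ab+bd=ca+dc=0$ and $a^2+bc=cb+d^2$. Substituting $d=s-a$, we get
\begin{equation*}
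[a,b]=-bs,\qquad [c,a]=-sc,\qquad [b,c]=s^2-sa-as .
\end{equation*}
Let $\mathfrak s$ be the closed two-sided ideal generated by $s$. These three commutators, and those of $s$ with $a,b,c$, lie in $\fm\mathfrak s+\mathfrak s\fm$. So the quotient of $R$ by the closure of $\fm\mathfrak s+\mathfrak s\fm$ is commutative, and by (1) this closure contains $s$. Hence $\mathfrak s\subset\fm^i$ for all $i$. Thus $s=0$ and $R$ is commutative.

\smallskip
\noindent(3) We now have $R=E[[a,b,c]]/\mathfrak a$ for some ideal $\mathfrak a$. By Proposition~\ref{propext}, it follows that $t=0$ and $\mathfrak a\subset(a,b,c)^2$. The second Betti number of $E$ over $R$ is then $3$ plus the minimal number of generators of $\mathfrak a$ (\cite[Thm.~2.3.2]{BH}). But $\Ext^2_R(E,E)=\Ext^2_{\cC_0}(S,S)$ injects into $\Ext^2_G(S,S)$, which has dimension $3$. So $\mathfrak a=0$.
\end{proof}

We move off the wall, and take $k=1$. The structure of the translations below is due to Ding \cite{Di2} for $F=\Q_p$ and to Su \cite{Su} in general. Realize $V$ as $E\oplus Ez$ in weight $-1$. Multiplication gives exact sequences
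\begin{equation}\label{euler}
0\ra P_{m+1}\otimes\det\ra V\otimes P_m\ra P_{m-1}\ra0 .
\end{equation}
With (\ref{dRseq}) we obtain
\begin{equation}\label{wall}
0\ra P'\ra\sU S\ra\Sc\ra0,\qquad 0\ra\Sc\ra P'\ra M\otimes\Sa\ra0 .
\end{equation}
So $\sU$ sends $\cC_0$ to $\cC_1$. By (\ref{euler}) and (\ref{lie}), $V^\vee\otimes\Sc$ is the direct sum of $S$ and a module on which $\fc=4$. Also $\fc=4$ on $V^\vee\otimes\Sa$. So $\sT$ is an exact functor $\cC_1\ra\cC_0$, with $\sT\Sc=S$ and $\sT\Sa=0$. There are no extensions, in any degree, between modules with distinct generalized eigenvalues of $\fc$. Hence, for $X\in\cC_1$ and $Y\in\cC_0$,
\begin{equation}\label{adj}
\Ext^i_G(\sU Y,X)=\Ext^i_G(Y,\sT X),\qquad \Ext^i_G(X,\sU Y)=\Ext^i_G(\sT X,Y).
\end{equation}
The next lemma extends to all degrees the wall-crossing argument used in \cite{Su} for $\Ext^1$.

\begin{lemma}\label{lemcross}
We have $\End_G(\Sc)=E$. For the pairs $(\Sa,\Sa)$, $(\Sa,\Sc)$ and $(\Sc,\Sa)$, the groups $\Ext^i_G$ have the dimensions stated in Corollary~\ref{corext}~(1), and vanish for $i\geq4$. The map $M\ra\Ext^1_G(\Sa,\Sc)$ defined by (\ref{wall}) is bijective.
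\end{lemma}
\begin{proof}
The space $\End_G(\Sc)$ injects into $\Hom_G(\sU S,\Sc)=\End_G(S)=E$. By \cite{Ku}, $\pi$ is compactly induced from a finite dimensional representation $\tau$ of an open subgroup $K$ that is compact modulo the centre. So $\Sa$ is coinduced from $\tau^\vee$, and Lemma~\ref{lemLaz} gives
\begin{equation*}
\Ext^i_G(\Sa,\Sa)=H^i(\fg,E)\otimes\Hom_K(\tau,\pi)=H^i(\fg,E).
\end{equation*}
This has dimensions $(1,0,0,1)$. The same lemma and Lemma~\ref{lemtree}~(1) show that $\Ext^i_G(-,\Sa)$ and $\Ext^i_G(-,\Sc)$ vanish for $i\geq5$.

Put $A^i=\Ext^i_G(\Sa,\Sc)$. By (\ref{adj}), $\Ext^*_G(\Sa,\sU S)=0$, so $\Ext^i_G(\Sa,P')=A^{i-1}$. The second sequence in (\ref{wall}) then gives a long exact sequence
\begin{equation*}
\cdots\ra A^i\ra A^{i-1}\ra M\otimes H^i(\fg,E)\ra A^{i+1}\ra A^i\ra\cdots .
\end{equation*}
Starting from degree $0$, we get $A^0=0$, $A^1\cong M$ and $A^2\cong A^1$. As $A^5=0$, we get $A^4=0$. There remains $0\ra A^3\ra A^2\ra M\ra0$, so $A^3=0$. The groups $\Ext^i_G(\Sc,\Sa)$ sit in a sequence of the same shape, because $\Ext^*_G(\sU S,\Sa)=0$.
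\end{proof}

\begin{proof}[Proof of Theorem \ref{thmreg}]
For $k\geq1$, tensoring with $\Sym^{k-1}V$ and taking the generalized eigenspace $\fc=k^2$ is a translation between regular infinitesimal characters. It is an equivalence, whose inverse is the adjoint translation (\cite{BG}). It sends $\pi^\vee$ to $\Sym^{k-1}V\otimes\pi^\vee$. It sends $P_0$ to $P_{1-k}$, because $\Sym^{k-1}V\otimes P_0$ is filtered by $P_{1-k}$ and twists of $P_{3-k},\dots,P_{k-1}$. It preserves $\Ext^*_G$, as in (\ref{adj}). So we need only consider $k\leq1$.

\smallskip
\noindent(1) By Lemma~\ref{lemcross}, $\cC_1$ is abelian with simple objects $\Sa$ and $\Sc$. Let $\Qa$ and $\Qc$ be their projective covers, and $Q$ that of $S$ in $\cC_0$. In this step, all maps are morphisms of pro-objects. Following Soergel's approach to category $\cO$ (\cite{So}), we compute $\End(\Qa\oplus\Qc)$ through its action on the maps to $\Qc$.

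By (\ref{adj}), $\sU Q$ is projective and has $\Sc$ as its largest semisimple quotient, so $\Qc=\sU Q$. On $\cC_1$ there is a unique nilpotent endomorphism $\lambda$ of the identity functor with $\fc=(1+\lambda)^2$. On $\sU Y=V\otimes Y$ we have
\begin{equation*}
\lambda=1+h\otimes h+2u_+\otimes u_-+2u_-\otimes u_+,\qquad \lambda^2=1\otimes\fc .
\end{equation*}
Indeed, a direct calculation shows that this operator has square $1\otimes\fc$, hence is nilpotent, and satisfies $\fc=(1+\lambda)^2$. On $\sU S$ it is non-zero, since $u_+\neq0$ on $S$. It kills $P'$, so it factors through $\Sc$.

By (\ref{wall}), $\sU S$ contains each of $\Sa$ and $\Sc$ twice. The functors $Y\mapsto\Hom_G(\Qc,\sU Y)$ and $Y\mapsto\Hom_G(\Qa,\sU Y)$ are exact and $R$-linear. So $\End_G(\Qc)$ and $I:=\Hom_G(\Qa,\Qc)$ are free $R$-modules of rank $2$, with reductions $\Hom_G(\Qc,\sU S)$ and $\Hom_G(\Qa,\sU S)$ modulo $\fm$. In the first reduction, $1$ and $\lambda$ are linearly independent. Hence $\End_G(\Qc)=\tR$. The second reduction is killed by $\lambda$. Hence $I$ is a maximal Cohen--Macaulay $\tR$-module of rank one that needs exactly two generators. The divisor class group of the ordinary double point $\tR=\bS_0$ consists of the modules $\bS_n$, and $\bS_n$ needs $|n|+1$ generators. So $I\cong\bS_{\pm1}$. Replacing $\lambda$ by $-\lambda$ in (\ref{conifold}) exchanges these two modules, so we may assume that $I=\bS_{-1}=\tR x_1+\tR x_2$.

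The algebra $\End_G(\Qa\oplus\Qc)$ acts $\tR$-linearly, on the right, on $\Hom_G(\Qa\oplus\Qc,\Qc)=\bS_{-1}\oplus\bS_0$. This defines a homomorphism
\begin{equation}\label{struk}
\End_G(\Qa\oplus\Qc)\longrightarrow\Lambda,\qquad y\mapsto\overline y ,
\end{equation}
and we must show that it is bijective. Put $J=\Hom_G(\Qc,\Qa)$. By Lemma~\ref{lemcross}, the radical of $\Qa$ is a quotient of $\Qc^{\oplus2}$. So $J$ is generated by two elements over $\tR$, and the radical of $\End_G(\Qa)$ is $JI$. In particular there are $y_1',y_2'\in J$ such that
\begin{equation}\label{lam1}
2\lambda=y_1'x_1+y_2'x_2\quad\text{on }\Qa .
\end{equation}
Compose with $x_1$ on the left, and cancel $x_1$ in the domain $\bS$. We get $x_1\overline y{}_1'+x_2\overline y{}_2'=2\lambda=x_1y_1+x_2y_2$ in $\bS$, and so
\begin{equation}\label{lam2}
2\lambda=x_1y_1'+x_2y_2'\quad\text{on }\Qc .
\end{equation}
It also follows that $\overline y{}_1'=y_1+x_2r$ and $\overline y{}_2'=y_2-x_1r$ for some $r\in\bS_2$. Thus $x_1,x_2,\overline y{}_1',\overline y{}_2'$ are coordinates on $\bS$. The $y_i'$ are then independent modulo the maximal ideal of $\tR$, so they generate $J$. We conclude that the source of (\ref{struk}) is topologically spanned by the two idempotents and the alternating words in the $x_i$ and the $y'_j$. These satisfy
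\begin{equation*}
x_1y_j'x_2=x_2y_j'x_1,\qquad y_1'x_iy_2'=y_2'x_iy_1'\qquad(i,j\in\{1,2\}).
\end{equation*}
The first relations hold in $I=\bS_{-1}$. The second follow on substituting (\ref{lam1}) and (\ref{lam2}) in $\lambda y_j'=y_j'\lambda$. So a word depends only on its source and on the corresponding commutative monomial. For each source and target, these monomials form a topological basis of the corresponding entry of $\Lambda$. Hence (\ref{struk}) is bijective.

\smallskip
\noindent(2) Let $-\lambda$ be the eigenvalue of $\nu$ on $\ell$. This makes $\tg$ a small resolution of the cone $\lambda^2=a^2+bc$. Its exceptional curve is $\bP^1$, with homogeneous coordinates $y_1,y_2$ and normal bundle $\cO(-1)^{\oplus2}$. The completion of $H^0(\tg,\cO(n))$ at the vertex is $\bS_n$. By Van den Bergh's theorem (\cite{VdB}), $\mathcal P=\cO(1)\oplus\cO$ is a tilting bundle: the functor $R\Hom(\mathcal P,-)$ is an equivalence from $D^b(\Coh\tg)$ to the bounded derived category of finitely generated right $\End(\mathcal P)$-modules. The completion of $\End(\mathcal P)$ at the vertex is $\Lambda$. The complexes supported on $\bP^1$ correspond to the complexes supported at the vertex. By the Artin--Rees lemma, the latter form the bounded derived category of $\Lambda$-modules of finite length, which is $D^b(\cC_1)$.

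The summand $\cO$ corresponds to $\Qc$, and $\cO(1)$ to $\Qa$. The cohomology of line bundles on $\bP^1$ then shows that $\cO_{\bP^1}$ and $\cO_{\bP^1}(-1)[1]$ correspond to $\Sc$ and $\Sa$. The $R$-linear isomorphism $\Hom_G(Q,\sT X)=\Hom_G(\Qc,X)$ identifies $\sT$ with $R\Hom(\cO,-)=Rf_*$. Passing to left adjoints identifies $\sU$ with $Lf^*$.

\smallskip
\noindent(3) Let $\theta$ denote the comparison map. It suffices to treat simple objects. By (2) and the description of the normal bundle, the groups $\Ext^*_{\cC_1}$ between simple objects have the dimensions listed in Corollary~\ref{corext}~(1), and vanish in higher degrees. As $\theta$ is injective in degrees $\leq2$, Lemma~\ref{lemcross} shows that it is bijective for $(\Sa,\Sc)$ and $(\Sc,\Sa)$. It is bijective for $(\Sa,\sU S)$, where both sides vanish by adjunction. By (\ref{wall}) and the five lemma, it is bijective for $(\Sa,P')$, and then for $(\Sa,\Sa)$.

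Now put $A^i=\Ext^i_G(\Sc,\Sc)$. We have $A^0=E$, $A^1=\Ext^1_{\cC_1}(\Sc,\Sc)=0$, and $A^i=0$ for $i\geq5$. By (\ref{wall}) and (\ref{adj}) there are exact sequences
\begin{gather*}
\cdots\ra A^i\ra\Ext^i_G(S,S)\ra\Ext^i_G(P',\Sc)\ra A^{i+1}\ra\cdots,\\
\cdots\ra\Ext^i_G(M\otimes\Sa,\Sc)\ra\Ext^i_G(P',\Sc)\ra A^i\ra\cdots .
\end{gather*}
By induction the $A^i$ are finite dimensional. The second sequence gives $\Ext^i_G(P',\Sc)=A^i$ for $i\geq3$. The first then gives $A^4=0$, and a surjection from the line $\Ext^3_G(S,S)$ onto $\Ext^3_G(P',\Sc)=A^3$. The pairs $(S,S)$ and $(\Sa,\Sc)$ have Euler characteristic zero, hence so does $(\Sc,\Sc)$. Thus $1+\dim A^2=\dim A^3\leq1$. So $A^2=0$, $\dim A^3=1$, and the surjection above is bijective. It follows that both maps in
\begin{equation*}
\Ext^2_G(M\otimes\Sa,\Sc)\ra\Ext^2_G(P',\Sc)\ra A^3
\end{equation*}
are surjective. They commute with $\theta$, and the first group lies in the image of $\theta$. So $\theta$ is onto $A^3$, and it is bijective for $(\Sc,\Sc)$. Finally, the case of $(S,S)$ in $\cC_0$ follows by adjunction from that of $(\sU S,\Sc)$.
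\end{proof}

\begin{proof}[Proof of Corollary \ref{corext}]
By Theorem~\ref{thmreg}, all the groups can be computed on $\tg$. This is a smooth threefold with trivial canonical bundle, so the duality in (1) is Serre duality for complexes with proper support. The dimensions were obtained above. We have $\Ext^1_G(\Sa,\Sc)=\Hom(\cO_{\bP^1}(-1),\cO_{\bP^1})$. So $X_\cL$ corresponds to the cone of a non-zero map $\cO_{\bP^1}(-1)\ra\cO_{\bP^1}$, which is the skyscraper sheaf at its zero. Distinct lines give distinct points. Parts (2) and (3) are now the usual properties of skyscraper sheaves on a smooth threefold.
\end{proof}

\begin{remark}\label{remabs}
On coadmissible objects of $\cC_k$, our groups agree with the extension groups of abstract modules over the distribution algebra with fixed central character. Indeed, $\Sa$ and the $P_m$ have finite resolutions by modules coinduced from Banach modules. So it suffices to treat a compact group $K$, a coadmissible $X$ and a Banach $Y$. Let $\cD_r$ be the Noetherian Banach completions of $\cD(K)$, which are flat over it (\cite{ST2}), and put $X_r=\cD_r\otimes_{\cD(K)}X$. For $r$ close to $1$, the abstract groups are $\Ext^i_{\cD_r}(X_r,Y)$. A resolution of $X_r$ by finite free modules splits as a complex of Banach spaces, so these groups are computed by the continuous bar complex $\Hom(\cD_r^{\ho\bullet}\ho X_r,Y)$. The colimit over $r$ is the continuous bar complex for $\cD(K)$, which computes $\Ext^i_K(X,Y)$ by the proof of Lemma~\ref{lemLaz}. We do not discuss the comparison with the solid formalism used in \cite{LSW}.
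\end{remark}

\end{document}
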